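\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{remark}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{lem}[dfn]{Lemma}
\numberwithin{equation}{section}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\newcommand{\bff}{\mathbf f}\newcommand{\bg}{\mathbf g}
\newcommand{\bl}{\mathbf l}\newcommand{\mm}{\mathbf m}
\newcommand{\bn}{\mathbf n}\newcommand{\bq}{\mathbf q}
\newcommand{\bu}{\mathbf u}\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}\newcommand{\bz}{\mathbf z}
\newcommand{\bD}{\mathbf D}\newcommand{\bF}{\mathbf F}
\newcommand{\bI}{\mathbf I}\newcommand{\bR}{\mathbf R}
\newcommand{\bT}{\mathbf T}\newcommand{\bU}{\mathbf U}
\newcommand{\BR}{\mathbb R}\newcommand{\fp}{\mathfrak p}
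\newcommand{\CA}{\mathcal A}\newcommand{\CF}{\mathcal F}
\newcommand{\CL}{\mathcal L}\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}\newcommand{\CR}{\mathcal R}
\newcommand{\DV}{\operatorname{Div}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\pd}{\partial}\newcommand{\ep}{\varepsilon}
\newcommand{\nS}{\nabla_{\Sigma}}

\begin{document}
\title{On global expanding solutions to the free boundary problem\\
of the Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an isolated mass of viscous incompressible fluid in $\BR^N$,
$N\ge2$, whose free surface carries no surface tension. Solonnikov and
Shibata proved that the fluid comes to rest if its initial velocity is small
and orthogonal to the rigid motions. We obtain global in time solutions of
another kind, for open sets of data subject to no symmetry, smallness or
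orthogonality condition. The fluid expands for ever as a closed sheet with
diameter of order $t$ and thickness of order $t^{1-N}$, and each particle moves
asymptotically freely up to an explicit logarithmic correction. Every solution
of this kind is stable. A radially moving spherical shell of any thickness is
of this kind exactly when its initial flux exceeds an explicit threshold. The
limit shapes and mass distributions are dense among all closed hypersurfaces
with positive densities. The proof rests on an energy estimate in the
degenerating domain whose growth exponent does not depend on the number of
derivatives.
\end{abstract}

\section{Introduction}

We study the long time behaviour of a finite mass of viscous incompressible
fluid moving by inertia in empty space. At time $t$ the fluid fills a bounded
domain $\Omega_t\subset\BR^N$, $N\ge2$. Its velocity $\bv$ and pressure $\fp$ satisfy
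\begin{equation}\label{NS}
\begin{aligned}
\pd_t\bv+(\bv\cdot\nabla)\bv-\DV\bT(\bv,\fp)=0,\quad \dv\bv&=0
&&\text{in }\Omega_t,\\
\bT(\bv,\fp)\bn=0,\quad V_{\bn}&=\bv\cdot\bn&&\text{on }\pd\Omega_t,
\end{aligned}
\end{equation}
and $(\Omega_t,\bv)=(\Omega_0,\bv_0)$ at an initial time $t_0$. Here
$\bT(\bv,\fp)=-\fp\bI+\mu\bD(\bv)$ with a constant $\mu>0$,
$\bD(\bv)=\nabla\bv+(\nabla\bv)^{\top}$, $\bn$ is the unit normal and $V_\bn$ is the
normal velocity of the boundary. We call $(\Omega_0,\bv_0)$ \emph{admissible} if
$\Omega_0$ is a bounded smooth domain, $\bv_0$ is smooth on $\overline\Omega_0$,
$\dv\bv_0=0$, and $\bD(\bv_0)\bn$ is parallel to $\bn$ on $\pd\Omega_0$.
Smooth always means $C^\infty$.

Earlier work on the evolution beyond a short time deals with three kinds of solutions:
\begin{itemize}
\item[(1)] solutions which tend to an equilibrium;
\item[(2)] solutions which break down in finite time;
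\item[(3)] solutions with rotational symmetry.
\end{itemize}
In case (1), Solonnikov \cite{Sol1} and, in the maximal $L_p$-$L_q$ regularity
class, Shibata \cite{Sh} proved global existence and exponential decay for
\eqref{NS} when $\bv_0$ is small and orthogonal to all rigid motions. With surface
tension, rotating equilibrium figures can be stable as well \cite{Sol2}. For
layers of fluid near rest we refer to Beale \cite{Be} and Guo and Tice \cite{GT}.
In case (2), splash singularities were constructed by Castro, C\'ordoba,
Fefferman, Gancedo and G\'omez-Serrano \cite{CCFGG} and by Coutand and Shkoller
\cite{CS}, and with surface tension by Giga and Gu \cite{GG}. Thus large data
need not give global solutions. In case (3), Bytev \cite{By} analysed the motion
of a plane rotating ring, and Andreev and Ryabitskii \cite{AR} examined the
stability of a spherical layer by the perturbation method.

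These results leave open what a global solution without symmetry can look like
when the hypotheses of \cite{Sol1,Sh} fail. The orthogonality condition is not
a technical one. Angular momentum is conserved, and for $N=3$ problem \eqref{NS}
has no rigidly rotating solution to converge to. Indeed, the pressure of such a
solution would vanish on the boundary and be affine on lines parallel to the
axis, so it would vanish identically. To our knowledge, no open set of data
has been shown to generate global solutions of \eqref{NS} that stay away from
the equilibria. Stable expansion is known for ideal \emph{gases}, by the work of
Had\v zi\'c and Jang \cite{HJ} and Shkoller and Sideris \cite{SS} on the affine
motions of Sideris \cite{Si}; see Hu, Xin and Yuan \cite{HXY} for viscous gases in
spherical symmetry. A gas can expand in all directions, whereas a liquid keeps
its volume and has to become thin.

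Our purpose is to construct such open sets and to determine the asymptotic
behaviour of their solutions. The solutions are closed sheets which grow
linearly in time and whose limit can be close to any closed hypersurface. Their
kinetic energy does not tend to zero, and their angular momentum is in general
not zero.

The continuation arguments of \cite{Sol1,Sh} rely on exponential decay in a
domain which stays close to $\Omega_0$. Here the velocity does not decay, and the
ratio of diameter to thickness grows like $t^N$. In such a domain the dissipation
gives no uniform control of the antisymmetric part of the velocity gradient.
We use instead the fact that the stress in an expanding sheet approaches the
\emph{positive} tension $2\mu Nt^{-1}(\bI-\bn\otimes\bn)$, whatever the shape of the
sheet. The one term of highest order which contains the antisymmetric part
then turns out to be the time derivative of a positive energy. It follows that
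tangential derivatives of order $K$ grow at most like $t^\gamma$ with $\gamma$
\emph{independent of $K$}. By interpolation, any fixed number of derivatives
costs only an arbitrarily small power of $t$, and the equations themselves then
give the precise behaviour.

Several tools are taken from earlier work. We use Alinhac's good unknown
\cite{Al} together with conormal derivatives, as Masmoudi and Rousset \cite{MR}
did for free surface flows. Playing a growing high norm against a decaying low
norm is the idea of the two-tier energy method of \cite{GT}. The stress of a
thin viscous sheet is classical at the formal level, see Howell \cite{Ho}; a
thin layer limit over a rigid bottom was justified by Bresch and Noble \cite{BN}.

We close this section with some notation. We write
$(\nabla\bv)_{ij}=\pd_jv_i$, $(\DV\bT)_i=\sum_j\pd_jT_{ij}$,
$(\ba\otimes\bb)_{ij}=a_ib_j$, $A:B=\sum A_{ij}B_{ij}$ and
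$D_t=\pd_t+\bv\cdot\nabla$. Two pairs $(\Omega,\bv)$ and $(\Omega',\bv')$ are
\emph{$\delta$-close in $C^k$} if there is a diffeomorphism
$Y:\overline\Omega\to\overline{\Omega'}$ with
$\|Y-{\rm id}\|_{C^k}+\|\bv'\circ Y-\bv\|_{C^k}<\delta$. The same words are used for two
solutions on a compact time interval. In that case $Y$ depends on $t$, the norms
are taken in $(t,x)$, and the pressures are included. The letter $C$ stands for
constants which may differ at each occurrence.

\section{Main Results}

For $t\ge1$ we introduce the self-similar variables
\[
s=\log t,\quad \kappa=e^{-s},\quad \ep=e^{-Ns},\quad X=x/t,\quad
\bw=\bv-X,\quad \pi=t\fp-2\mu .
\]
Except in Section \ref{sec:loc} and where we indicate otherwise, $\nabla$, $\DV$ and $\bD$ now refer to $X$.
Put $\bT=-\pi\bI+\mu\bD(\bw)$ and $D_s=\pd_s+\bw\cdot\nabla$. Then \eqref{NS} is the case
$\bff=0$ of
\begin{equation}\label{SS}
D_s\bw+\bw=\kappa\DV\bT+\bff,\quad \dv\bw=-N\quad\text{in }t^{-1}\Omega_t,\qquad
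\bT\bn=0\quad\text{on }t^{-1}\pd\Omega_t,
\end{equation}
where the boundary moves with the velocity $\bw$. The force $\bff$ serves only as an
auxiliary device in one construction.

Let $\Sigma\subset\BR^N$ be a smooth, compact, connected, embedded hypersurface without
boundary. Let $\nu$ be its outer unit normal, $\nS$ its tangential gradient and
$W=\nS\nu$. Fix $r_0>0$ such that $(\omega,r)\mapsto\omega+r\nu(\omega)$ embeds
$\Sigma\times[-r_0,r_0]$, and set $Q=\Sigma\times[0,1]$.

\begin{dfn}
A smooth solution is a \emph{shell over $\Sigma$} for $s$ in an interval $I$ if there
is a smooth function $r:I\times Q\to[-r_0,r_0]$ with $h:=\ep^{-1}\pd_yr>0$ such that
\[
(\omega,y)\mapsto X=\omega+r(s,\omega,y)\nu(\omega)
\]
maps $Q$ onto $t^{-1}\overline\Omega_t$, and $y$ is constant along particle paths.
\end{dfn}

For a shell we regard all quantities as functions of $(s,\omega,y)$, and $\pd_s$ and
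$\nS$ are taken in these coordinates. We set $j=\det(\bI+rW)$ and $J=hj$, so
that $dx=J\,d\omega\,dy$. We write $\bn$ for the unit normal of the surfaces $y={\rm const}$.
Let $Z_0=\pd_s$ and let $Z_1,\dots,Z_N$ be the components of $\nS$. A product of
$|\alpha|$ of these fields, in any order, is denoted by $Z^\alpha$, and
\[
|u|_k=\max_{|\alpha|\le k}\sup_Q|Z^\alpha u(s,\cdot)|.
\]

\begin{dfn}\label{def:exp}
A global solution of \eqref{NS} is \emph{expanding} if it is a shell over some
$\Sigma$ for all large $s$, with $\sup|r|<r_0$ and $\inf h>0$, and if for every $k$
\begin{equation}\label{exp}
|h|_k\le C_k,\qquad
|\pd_sr|_k+|\bw|_k+|\nabla\bw+N\bn\otimes\bn|_k+|\pi+2\mu N|_k\le C_k\,se^{-s}.
\end{equation}
\end{dfn}

The next theorem explains this definition in the original variables.

\begin{thm}\label{thm:asy}
For an expanding solution, $r$ and $\int_0^1J\,dy$ converge in $C^\infty(\Sigma)$ to
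functions $r_\infty(\omega)$ and $\bar J_\infty(\omega)>0$, which we call the \emph{profile}.
Both components of $t^{-1}\pd\Omega_t$ converge smoothly to
$\Sigma_\infty=\{\omega+r_\infty\nu\}$. Let $\rho$ be the density on $\Sigma_\infty$ of the image of the
measure $\bar J_\infty d\omega$. Then $\Omega_t$ has thickness $(\rho+o(1))t^{1-N}$, and
uniformly in $\Omega_t$
\begin{gather*}
\bv=\frac xt+O\Bigl(\frac{\log t}{t}\Bigr),\qquad
\nabla_x\bv=\frac{\bI-N\bn\otimes\bn}{t}+O\Bigl(\frac{\log t}{t^2}\Bigr),\qquad
\fp=-\frac{2\mu(N-1)}{t}+O\Bigl(\frac{\log t}{t^2}\Bigr).
\end{gather*}
For every particle path $x(t)$ there are $V\in\Sigma_\infty$ and $x_\infty\in\BR^N$ with
\[
x(t)=tV-2\mu N\bigl(\nabla_{\Sigma_\infty}\log\rho+\mathbf H\bigr)(V)\log t+x_\infty+O(t^{-1}\log t),
\]
where $\mathbf H=-(\dv_{\Sigma_\infty}\bn)\bn$ is the mean curvature vector of $\Sigma_\infty$.
\end{thm}

Our main result says that this behaviour is stable.

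\begin{thm}\label{thm:stab}
Let an admissible pair $(\Omega_0,\bv_0)$ generate an expanding solution. Then there
are an integer $k$ and $\delta>0$ such that every admissible pair which is
$\delta$-close to $(\Omega_0,\bv_0)$ in $C^k$ generates a unique global solution of
\eqref{NS}. This solution is smooth for $t>t_0$ and expanding.
\end{thm}

The following two theorems supply solutions to which Theorem \ref{thm:stab} applies.
For $R_0,\beta>0$ we put
\[
A(R)=\int_R^{(R^N+\beta)^{1/N}}\!\!z^{1-N}dz,\qquad
c_*=\frac{2\mu(N-1)\beta}{\sqrt{A(R_0)}}\int_{R_0}^\infty\frac{dR}{R(R^N+\beta)\sqrt{A(R)}}<\infty .
\]

\begin{thm}\label{thm:rad}
Let $\Omega_0=\{R_0^N<|x|^N<R_0^N+\beta\}$ and $\bv_0=c_0x/|x|^N$ with $c_0>0$. The solution
is global, and it is expanding if and only if $c_0>c_*$. Consequently, if
$c_0>c_*$, all admissible data sufficiently close to $(\Omega_0,\bv_0)$ in some $C^k$
generate global expanding solutions.
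\end{thm}

\begin{thm}\label{thm:shape}
Let $\Sigma$ be any hypersurface as above and let $\rho_0$ be a smooth positive function
on $\Sigma$. For every $k$ and $\delta>0$ there is an expanding solution of \eqref{NS},
which is a shell over $\Sigma$ from its initial time on, such that
$\|r_\infty\|_{C^k(\Sigma)}+\|\bar J_\infty-\rho_0\|_{C^k(\Sigma)}<\delta$.
\end{thm}

\begin{remark}
(1) Adding a small rigid motion to $\bv_0$ preserves admissibility. Hence the
data with nonzero angular momentum about the centre of mass are open and dense
among those which generate expanding solutions. For all of these data the
orthogonality condition of \cite{Sol1,Sh} fails in every Galilean frame.

\noindent(2) In Theorem \ref{thm:rad} the shell need not be thin; $\Omega_0$ may be a
ball with an arbitrarily small cavity. For $N=3$, Theorem \ref{thm:shape} gives
limit surfaces of every genus, knotted or not.

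\noindent(3) All our domains enclose a cavity. We make no claim about drops
diffeomorphic to a ball, or about small rotating data in a given domain.
\end{remark}

\section{A proof of a local in time theorem for smooth solutions}\label{sec:loc}

In this section we work in the variables $(t,x)$. We need smoothness, a
continuation criterion and continuous dependence on the domain. We derive them
from the following case of \cite[Theorem 3.2]{Sh}, where the space $W^{-1}_q$ is
also defined. All time norms are taken over $(0,T)$.

\begin{thm}[Shibata]\label{thm:MR}
Let $2<p<\infty$, $N<q<\infty$, $0<T\le1$, and let $\Omega$ be a bounded $C^2$ domain. Let
$f\in L_p(L_q)$, let $g_1,g_2\in L_p(W^1_q)\cap W^1_p(W^{-1}_q)$, and let $g_1=\dv g_3$ with
$g_3\in W^1_p(L_q)$. Assume that $g_1,g_2,g_3$ vanish at $t=0$. Then
\[
\pd_t\bz-\DV\bT(\bz,\vartheta)=f,\quad\dv\bz=g_1,\quad
\bT(\bz,\vartheta)\bn|_{\pd\Omega}=g_2,\quad\bz|_{t=0}=0
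\]
has a unique solution $\bz\in\mathbb E:=L_p(W^2_q)\cap W^1_p(L_q)$, $\vartheta\in L_p(W^1_q)$.
It is bounded by the norms of the data, with a constant independent of $T$.
\end{thm}

The bound for $\vartheta$ follows from that for $\bz$ by the equation and the boundary
condition. In the next proposition we allow a smooth force $\bff(t,x,y)$ in
\eqref{NS}, where $y$ is smooth on $\overline\Omega_0$ and $D_ty=0$. Uniqueness is
understood in the class of solutions whose Lagrangian velocity is locally in $\mathbb E$.

\begin{prop}\label{prop:loc}
{\rm(1)} Admissible data generate a unique maximal solution on an interval
$[t_0,T_*)$. It is smooth for $t>t_0$ if $\bff=0$, and also if it is known to be
smooth on some interval $[t_0,t_1]$ with $t_1>t_0$.

\noindent{\rm(2)} There is $k_*=k_*(N)$ with the following property. Suppose that the solution is smooth for $t>t_0$
and that, on each bounded interval $[t_1,T)\subset(t_0,T_*)$, the
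functions $D_t^i\bv$ with $i\le k_*$ are bounded and $\Omega_t=Y_t(\Omega)$ for a fixed smooth
domain $\Omega$, with $Y_t$ bounded in $C^{k_*}$ and $Y_t^{-1}$ uniformly Lipschitz. Then $T_*=\infty$.

\noindent{\rm(3)} Let $\bff=0$ and $t_0<t_1<t_2<T_*$, and let $l$ and $\delta'>0$ be given. There
are $k$ and $\delta>0$ such that admissible data $\delta$-close in $C^k$ to the given data
generate solutions which exist up to $t_2$ and are $\delta'$-close in $C^l$ to the given
solution on $[t_1,t_2]$.
\end{prop}

\begin{proof}
We take $t_0=0$ and use the parameter trick of Angenent \cite{An}.

\emph{The solution map.} Fix a smooth domain $\Omega$. We describe data by an embedding
$Y$ of $\overline\Omega$, the field $\bu_0=\bv_0\circ Y$ and the function $y$, all in $C^3(\overline\Omega)$.
With $x=Y+\int_0^t\bu$ and $\CA=\nabla_\xi x$, the Lagrangian form of the problem is
\begin{gather*}
\CA^\top(\pd_t\bu-\mu\Delta_x\bu-\bff)+\nabla_\xi\vartheta=0,\qquad
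\dv_\xi\bigl((\det\CA)\CA^{-1}\bu\bigr)=0,\\
\mu\CA^\top\bD_x(\bu)\CA^{-\top}\bn-\vartheta\bn=0\quad\text{on }\pd\Omega .
\end{gather*}
The pair $(\bu,\vartheta)(\lambda t)$ solves the same system with $\lambda^{-1}\pd_t$,
$x=Y+\lambda\int_0^t\bu$ and $\bff(\lambda t,x,y)$; we keep $\lambda$ as a parameter near $1$.

To solve the system near a given triple $(Y_*,\bu_*,y_*)$, we transport it to $Y_*(\Omega)$,
so that $Y_*={\rm id}$. We write $\bu=\bu_0+\bz$ and subtract from $\vartheta$ an extension of
the initial value of $\mu\bn\cdot\CA^\top\bD_x(\bu)\CA^{-\top}\bn$. From the last two equations we
subtract their values at $t=0$, which are zero for admissible data. The result is
the linear problem of Theorem \ref{thm:MR}, with right-hand sides which do not
contain the pressure and which satisfy the conditions at $t=0$.

The space $L_\infty(W^1_q)\cap W^1_p(L_q)$ is an algebra. By \cite[Lemma 3.3]{Sh}, its product with
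$\nabla\bu$, $\bu\in\mathbb E$, lies in the space for $g_1,g_2$. Hence the right-hand sides are
smooth functions of $(\bz,Y,\bu_0,y,\lambda)$. In this algebra $\CA-\bI$ and $\nabla_\bz\CA$ have size
$O(\|Y-{\rm id}\|_{C^3}+T^{1/p})$ for bounded $\bz$, where $\nabla_\bz$ is the derivative with respect
to $\bz$. So for small $T$ we obtain a contraction, as in \cite[Section 3]{Sh}. Its
fixed point depends smoothly on $(Y,\bu_0,y,\lambda)$ in a neighbourhood of $(Y_*,\bu_*,y_*,1)$.
This gives existence and uniqueness, with an existence time which is uniform on
compact sets of data.

\emph{Smoothness.} Let $\phi_\sigma$ be a composition of flows of smooth fields tangent to
$\pd\Omega$. By uniqueness, the data $(Y,\bu_0,y)\circ\phi_\sigma$ and the parameter $\lambda$ give the
solution $(\bu,\vartheta)(\lambda t,\phi_\sigma(\xi))$. For smooth data we may differentiate in
$(\lambda,\sigma)$ any number of times. Hence for $t>0$ the boundary is smooth in space and
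time, and $(\bv_i,\fp_i)=D_t^i(\bv,\fp)\in W^2_q\times W^1_q$ for all $i$.

Applying $D_t^i$ to \eqref{NS} gives a stationary Stokes system for $(\bv_i,\fp_i)$ with
traction boundary condition. Its data consist of $\bv_{i+1}$, of $D_t^i\bff$, and of
products of derivatives of $(\bv_{i'},\fp_{i'})$ with $i'<i$. If these earlier pairs lie in
$W^l_q\times W^{l-1}_q$, $l\ge2$, and $\bv_{i+1},D_t^i\bff\in W^{l-2}_q$, then the elliptic theory
\cite{ADN} gives $(\bv_i,\fp_i)\in W^l_q\times W^{l-1}_q$. The corresponding estimate involves in addition
$\|\bv_i\|_{L_q}$. We argue by induction on $i$, successively for $l=2,4,\dots$. When
$\bff\ne0$ we also use that $y$ is bounded in $W^l_q$ as soon as $\bv$ is, starting from a time
at which the solution is smooth. Restarting with new labels at later times,
we obtain (1).

Under the hypotheses of (2), the same induction bounds $\bv$ and $y$ in $C^4$ on
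$[t_1,T)$. The data at these times are then relatively compact in $C^3$, so the solution
continues beyond $T$.

Finally, for nearby data each of the above bounds depends on only one $C^k$ norm
of the data. Closeness in $\mathbb E\times L_p(W^1_q)$ and boundedness in a high norm imply
closeness in $C^l$ for positive times, by interpolation. Finitely many such steps give (3).
\end{proof}

\section{Some growth properties of higher derivatives}

Let a solution of \eqref{SS} be a shell over $\Sigma$, with a force $\bff=\bff(s,\omega,y)$.
Put $B=(\bI+rW)^{-1}$ and $u_r=(\ep h)^{-1}\pd_yu=\nu\cdot\nabla u$. The chain rule gives
\begin{equation}\label{grad}
\nabla u=B\nS u+\mm\,u_r,\qquad \mm=\nu-B\nS r,\qquad \mm\cdot\nu=1,\qquad \bn=\mm/|\mm| .
\end{equation}
Let $\ba$ be the part of $B\bw$ tangent to $\Sigma$, and let $\bl=\mm/h=\ep\nabla y$. Since $D_sy=0$,
$\dv\bw=-N$ and $dX=\ep J\,d\omega\,dy$, we have
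\begin{equation}\label{kin}
\pd_sr=\bw\cdot\mm,\quad D_s=\pd_s+\ba\cdot\nS,\quad \pd_sJ+\dv_\Sigma(J\ba)=0,\quad
D_s\bl=-N\bl-(\nabla\bw)^\top\bl .
\end{equation}
In particular $\frac d{ds}\int_QuJ=\int_Q(D_su)J$. With $\bF=D_s\bw+\bw-\bff$, the momentum equation and the
boundary condition say that
\begin{equation}\label{weak}
\int_Q\bigl\{J\bF\cdot\varphi+\kappa J(\bT B):\nS\varphi+\kappa\ep^{-1}j\,\bT\mm\cdot\pd_y\varphi\bigr\}\,d\omega\,dy=0
\end{equation}
for all smooth $\varphi:Q\to\BR^N$. Writing $(\DV'\bT)_i=\sum_k(B\nS)_kT_{ik}$, we also have
\begin{equation}\label{trac}
(\bT\mm)_r=\kappa^{-1}\bF-\DV'\bT+\bT\mm_r,\qquad \bT\mm=0\ \text{ for }y=0,1 .
\end{equation}
Note that $(\nS r)_r=\nS h/h$, so that $\mm_r$ contains no negative power of $\ep$.

\begin{lem}\label{lem:alg}
The following hold with coefficients which are smooth functions of $(\omega,r,\nS r)$.
\begin{itemize}
\item[\rm(1)] For any vector field $\varphi$, $\nabla\varphi$ is a linear function of $(\nS\varphi,\bD(\varphi))$.
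\item[\rm(2)] $\nabla\bw+N\bn\otimes\bn$ and $\pi+2\mu N$ are linear functions of $(\nS\bw,\bT\mm)$.
\end{itemize}
\end{lem}

\begin{proof}
We have $\nabla\varphi=(\nS\varphi)B+\varphi_r\otimes\mm$. Up to terms in $\nS\varphi$, the vector $\bD(\varphi)\mm$
equals $|\mm|^2\varphi_r+(\varphi_r\cdot\mm)\mm$, and this determines $\varphi_r$. For (2) write
$A=\nabla\bw+N\bn\otimes\bn=(\nS\bw)B+\bb\otimes\mm$. The relation ${\rm tr}\,A=0$ determines $\bb\cdot\mm$. In
$\bT\mm=-(\pi+2\mu N)\mm+\mu(A+A^\top)\mm$, the part orthogonal to $\mm$ determines the rest
of $\bb$, and the part parallel to $\mm$ determines $\pi+2\mu N$.
\end{proof}

We collect the geometric quantities in $\bg=(r,Z_0r,\dots,Z_Nr,h)$. Given $M\ge1$, we
make the following hypothesis on an interval $[s_0,S]$ with $S\ge s_0+1$:
\begin{equation}\label{H}
h\ge M^{-1},\quad |\bg|_1\le M,\quad |\bw|_1\le\kappa^{3/4},\quad
|\nabla\bw+N\bn\otimes\bn|_1+|\pi+2\mu N|_1\le\kappa^{1/2}.
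\end{equation}
Let $P=\bI-\bn\otimes\bn$. The next lemma is proved in the appendix.

\begin{lem}\label{lem:korn}
Assume \eqref{H}, and let $\|\cdot\|$ be the norm of $L_2(Q)$ at a fixed time $s$.
For every $\lambda>0$ there are $C_\lambda$ and $s_\lambda$ such that, for $s\ge s_\lambda$ and all vector fields $\varphi$,
\begin{gather}
\ep\|\nabla\varphi\|\le\lambda\|\varphi\|+C_\lambda\ep\|\bD(\varphi)\|,\label{K1}\\
\|P(\nabla\varphi)P\|\le C_0(\|\bD(\varphi)\|+\|\varphi\|).\label{K2}
\end{gather}
\end{lem}

Here and below, $C_0$ and the constants in $O(\cdot)$ depend only on $M,\Sigma,r_0,\mu$. A
\emph{window} is an interval $I\subset[s_0,S]$ whose length is between $1$ and $2$, and $s_I$ is its
left end. On a window, $\kappa$ and $\ep$ are comparable to constants and are treated as
such in norm inequalities. We set
\[
\|u\|_k=\sum_{|\alpha|\le k}\|Z^\alpha u\|_{L_2(I\times Q)},\qquad
\CN_K(I)=\|(\bw,r)\|_K+\kappa^{1/2}\|(\bg,\bD(\bw))\|_K .
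\]

\begin{thm}\label{thm:grow}
There is $\gamma\ge1$, depending only on $M,\Sigma,r_0,\mu$, with the following property.
For every $K\ge2$ there are $s_K$ and $C_K$ such that, if $s_0\ge s_K$, and if \eqref{H} and
$|\bff|_K\le\kappa^{7/8}$ hold on $[s_0,S]$, then for all windows $I$
\[
\CN_K(I)\le C_K\,d\,e^{\gamma s_I},\qquad d:=1+e^{-\gamma s_0}\CN_K([s_0,s_0+1]).
\]
\end{thm}

\begin{proof}
We write $\CN=\CN_K(I)$. Constants $C$ may depend on $K$, but not on $s_0$, $S$ or $I$.
We write $a\prec\CN$ if for each $\lambda>0$ there are such constants $C_\lambda,s_\lambda$ with
$a\le\lambda\CN+C_\lambda$ on all windows with $s_I\ge s_\lambda$. For example, $\kappa^\sigma\CN\prec\CN$ for any $\sigma>0$.

\medskip\noindent\emph{Step 1. Pointwise bounds.}
By \eqref{H} and \eqref{kin}, $|\ba|_1+|\bF|_0+|\pd_sJ|_0\le C_0\kappa^{3/4}$ and
$\bT=2\mu NP+O(\kappa^{1/2})$. Hence \eqref{trac} gives $|(\bT\mm)_r|_0\le C_0\kappa^{-1/4}$.
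We differentiate in $r$ the formula of Lemma \ref{lem:alg}\,(2) and use
$(\nS\bw)_r=h^{-1}\nS(h\bw_r)$. Altogether we get
\begin{equation}\label{pt}
|\bT\mm|_0\le C_0\ep\kappa^{-1/4},\qquad|\nabla(\bw_r)|_0\le C_0\kappa^{-1/4}.
\end{equation}

\noindent\emph{Step 2. Terms of lower order.}
We use the Gagliardo-Nirenberg and Moser inequalities \cite[Ch.~13, \S3]{Ta}
on $I\times\Sigma$ for each $y$; sup norms in them are taken over the window. If $g$ is
bounded, $c$ is smooth and $|\alpha_1|+\dots+|\alpha_i|+|\beta|\le k$, then
\begin{gather}
\|c(\omega,g)Z^{\alpha_1}g\cdots Z^{\alpha_i}g\,Z^\beta u\|_0\le C(\|u\|_k+|u|_0\|g\|_k),\label{Mo}\\
\|[Z^K,b]u\|_0\le C(|Zb|_0\|u\|_{K-1}+|u|_0\|b\|_K).\label{Co}
\end{gather}
In \eqref{Co}, and from now on, $Z$ is one of the fields $Z_0,\dots,Z_N$.

Let $\CL(u)$ denote any finite sum of terms as in \eqref{Mo} with $g=\bg$, in which the total
order is at most $K$ and \emph{each} of $|\alpha_1|,\dots,|\alpha_i|,|\beta|$ is at most $K-1$. Note that
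$Z^Kr=Z^{K-1}(Zr)$ is of type $\CL(1)$. In a term of total order $K$, two factors
carry a derivative. So we may apply \eqref{Mo} with $g$ consisting of $\bg$ and its first derivatives, and obtain
\begin{equation}\label{L}
\begin{aligned}
\|\CL(u)\|_i&\le C(\|u\|_{K-1+i}+|u|_1\|\bg\|_{K-1+i})\quad(i=0,1),\\
\|\CL(u)\|_0&\le C(\|u\|_{K-1}+|u|_0\|\bg\|_K).
\end{aligned}
\end{equation}
By the inequality $\|u\|_{K-1}\le\lambda\|u\|_K+C_\lambda\|u\|_0$, \eqref{H} and Lemma \ref{lem:alg}\,(1),
\begin{equation}\label{low}
\|\bw\|_{K-1}+\kappa^{1/2}\|(\bg,\nabla\bw)\|_{K-1}\prec\CN .
\end{equation}
Therefore
\begin{equation}\label{low2}
\kappa^{1/2}\|\CL(1)\|_0+\kappa^{1/2}\|\CL(\nabla\bw)\|_0+\|\CL(\bw)\|_0+\|\bF-\pd_s\bw\|_{K-1}\prec\CN .
\end{equation}

To treat the pressure we put $\theta=\nu\cdot\bT\mm$ and write $\bT=\theta\bI+\bT^\circ$. Then
$\bT^\circ=\mu\bD(\bw)-\mu(\nu\cdot\bD(\bw)\mm)\bI$ does not contain $\pi$, and $\nu\cdot\bT^\circ\mm=0$.
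The $\nu$-component of $\bF=\kappa\DV\bT$ yields
\[
\theta=\ep\int_0^yh\,\nu\cdot\bigl(\kappa^{-1}\bF-\DV'\bT^\circ+\bT^\circ\mm_r\bigr)dy' .
\]
By \eqref{Mo}, \eqref{L} and \eqref{pt} we conclude that
\begin{equation}\label{theta}
\kappa\ep^{-1}\bigl(\|\theta\|_{K-1}+\|\CL(\theta)\|_0\bigr)\le C(\CN+1).
\end{equation}

\noindent\emph{Step 3. The unknowns of highest order.}
Fix $Z$ and put $\eta=Z^Kr$ and $\bq=-hZ^K\bl$. We apply $Z^K$ to $\pd_yr=\ep h$, to
$\pd_y\bw=\ep h\bw_r$ and to the formula for $\mm$. This gives
\[
\eta_r=\frac{Z^Kh}{h}+\CL(1),\quad Z^K(\bw_r)=(Z^K\bw)_r-\eta_r\bw_r+\CL(\nabla\bw),\quad
Z^K\mm=-B\nS\eta+\CL(1).
\]
By \eqref{grad} it follows that
\begin{equation}\label{comm}
\bq=\nabla\eta+\CL(1),\qquad Z^K\nabla\bw=\nabla Z^K\bw-\bw_r\otimes\nabla\eta+\CL(\nabla\bw).
\end{equation}
In particular $\|\nabla\eta\|_0+\|\bq\|_0\le C\|\bg\|_K$.

Pure derivatives control mixed ones, in the sense that
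\begin{equation}\label{pure}
\|u\|_K\le C\sum_{i=0}^N\|Z_i^Ku\|_0+C\|u\|_0,\qquad
\|\pd_su\|_{K-1}\le\lambda\|u\|_K+C_\lambda(\|\pd_s^Ku\|_0+\|u\|_0).
\end{equation}
Indeed, the system $(Z_1^K,\dots,Z_N^K)$ has injective symbol on $\Sigma$, and for the mixed terms one
expands in eigenfunctions of $\Delta_\Sigma$ and interpolates in $s$.

We apply \eqref{K1} to $Z^K\bw$ for each $Z$, and use \eqref{comm}, \eqref{pure} and $\ep\le\kappa^2$. This gives
\begin{equation}\label{topgrad}
\ep\|(\bg,\nabla\bw)\|_K\prec\CN .
\end{equation}

The good unknown $\bU_0=Z^K\bw-\eta\bw_r$ satisfies
$Z^K\nabla\bw=\nabla\bU_0+\eta\nabla(\bw_r)+\CL(\nabla\bw)$. Since $\dv\bw$ is constant,
$\dv(\bw_r)=\nabla\nu:(\nabla\bw)^\top$, where $\nu$ is extended as a constant along the normals
of $\Sigma$. Taking the trace, we find that $\dv\bU_0$ is of type $\CL(\nabla\bw)$. We remove it by setting
\[
\bR=\frac{\ep}{j}\Bigl(\int_0^yJ\dv\bU_0\,dy'\Bigr)\nu,\qquad \bU=\bU_0-\bR .
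\]
Since $\dv(\psi\nu)=j^{-1}(j\psi)_r$, we have $\dv\bU=0$. By \eqref{L} and \eqref{topgrad},
$\|\bR\|_1\prec\CN$. Moreover $|\bR_r|\le|\dv\bU_0|+C_0|\bR|$, so $\kappa^{1/2}\|\nabla\bR\|_0\prec\CN$ by
\eqref{low2}. Together with \eqref{pt} this proves
\begin{equation}\label{e1}
Z^K\nabla\bw=\nabla\bU+e_1,\qquad\kappa^{1/2}\|e_1\|_0\prec\CN .
\end{equation}
Consequently, using \eqref{K1} once more,
\begin{equation}\label{sizes}
\|(\bU,\eta)\|_0+\kappa^{1/2}\|(\bq,\bD(\bU))\|_0\le C(\CN+1),\qquad\ep\|\nabla\bU\|_0\prec\CN .
\end{equation}

Conversely, let $\CN_Z$ be defined like $\CN$, with $\|\cdot\|_K$ replaced by $\|Z^K\cdot\|_0$. The pair
$(\nS r,h)$ is a smooth function of $(\omega,r,\bl)$, so $Z^K(\nS r,h)=O(|\bq|)+\CL(1)$. Also
$\kappa^{1/2}\|\pd_sr\|_K\prec\CN$, because $\pd_sr=\bw\cdot\mm$. Hence
\begin{equation}\label{back}
\CN_Z\le C\bigl(\|(\bU,\eta)\|_0+\kappa^{1/2}\|(\bq,\bD(\bU))\|_0\bigr)+a\quad\text{with }a\prec\CN .
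\end{equation}

\noindent\emph{Step 4. The evolution equations.}
We claim that
\begin{align}
D_s\eta&=O(|\bU|+|\eta|)+e_2,&\|e_2\|_0&\prec\CN,\label{e2}\\
D_s\bq&=(\nabla\bU)^\top\mm+O(|\bq|)+e_3,&\kappa^{1/2}\|e_3\|_0&\prec\CN,\label{e3}\\
Z^K\bF&=D_s\bU+O(|\bU|+|\eta|)+e_4,&\|e_4\|_0&\prec\CN,\label{e4}
\end{align}
where the constants in $O(\cdot)$ do not depend on $K$.

Applying $Z^K$ to $\pd_sr=\bw\cdot\mm$ gives $D_s\eta=Z^K\bw\cdot\mm+\CL(\bw)$. Since
$Z^K\bw=\bU+\eta\bw_r+\bR$, this is \eqref{e2}.

Next, \eqref{Co} and $\|\ba\|_K\le C(\CN+1)$ give
\[
\|[Z^K,D_s]u\|_0\le C\kappa^{3/4}\|u\|_K+C|u|_1(\CN+1).
\]
Hence $\|[Z^K,D_s]\bw\|_0\prec\CN$ and $\kappa^{1/2}\|[Z^K,D_s]\bl\|_0\prec\CN$. The last equation of
\eqref{kin} yields
\[
D_sZ^K\bl=-NZ^K\bl-(\nabla\bw)^\top Z^K\bl-(Z^K\nabla\bw)^\top\bl+\CL(\nabla\bw)-[Z^K,D_s]\bl .
\]
We multiply by $-h$, use $|D_sh|\le C_0$ and insert \eqref{e1}. This proves \eqref{e3}.

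Finally, $Z^K\bF=(D_s+1)(\bU+\eta\bw_r+\bR)+[Z^K,D_s]\bw-Z^K\bff$. So \eqref{e4} follows from
\eqref{e2}, $|\bw_r|_1\le C_0$ and $\|\bR\|_1\prec\CN$.

\medskip\noindent\emph{Step 5. The energy inequality.}
If $Z=\pd_s$, we differentiate \eqref{weak} $K$ times. Otherwise we replace $\varphi$ by
$(Z^*)^K\varphi$, where $Z^*$ is the adjoint of $Z$, and integrate by parts on $\Sigma$. Recall that
$\pd_y\varphi=\ep h\varphi_r$. In the last two terms of \eqref{weak}, the derivatives may all fall on $\bT$, all on
the factor $h$ of $J$, or all on $\mm$. These three cases give
\[
\kappa J\bigl\{Z^K\bT:\nabla\varphi+\eta_r\bT:((\nS\varphi)B)-(\bT B\nS\eta)\cdot\varphi_r\bigr\}.
\]
All other contributions, including the commutators with $\nS$, are $\kappa$ times a linear
form in $(\nabla\varphi,\varphi)$ with coefficients of type $\CL(\bT)$. We add and subtract
$\eta_r\bT\mm\cdot\varphi_r$, replace $\nabla\eta$ by $\bq$ according to \eqref{comm}, and take $\varphi=\bU(s)$. Since
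$\dv\bU=0$, the term $Z^K\pi$ drops out, and we obtain
\begin{multline}\label{main}
\int_QZ^K(J\bF)\cdot\bU+\kappa\int_QJ\Bigl\{\frac\mu2Z^K\bD(\bw):\bD(\bU)
+\frac{\nu\cdot\bq}2\,\bT:\bD(\bU)-\bT\bq\cdot\bU_r\Bigr\}\\
=\kappa\int_Q\CL(\bT)\cdot(\nabla\bU,\bU).
\end{multline}
We call a function of $s$ a \emph{remainder} if, for every $\lambda>0$, its $L_1$ norm on each window
with $s_I\ge s_\lambda$ is at most $\lambda\CN^2+C_\lambda$.

The right-hand side of \eqref{main} is a remainder. To see this, write
$\CL(\bT)=\CL(\theta)+\CL(\bD(\bw))$. The first part contributes at most
$\kappa\ep^{-1}\|\CL(\theta)\|_0\cdot\ep\|(\nabla\bU,\bU)\|_0$, and we use \eqref{theta} and \eqref{sizes}. In the
second part we express $\nabla\bU$ through $\bD(\bU)$ and $\nS\bU$ by Lemma \ref{lem:alg}\,(1), and
integrate $\nS$ by parts. This gives the bound
\[
C\kappa\|\CL(\bD(\bw))\|_0\|\bD(\bU)\|_0+C\kappa\|\CL(\bD(\bw))\|_1\|\bU\|_0 .
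\]
Here we use \eqref{low2}, \eqref{sizes} and $\kappa\|\CL(\bD(\bw))\|_1\le C\kappa^{1/2}\CN$.

The only term on the left of \eqref{main} which contains the antisymmetric part of
$\nabla\bU$ is
\[
-\bT\bq\cdot\bU_r=-\bT\bq\cdot\bD(\bU)\nu+\bT\bq\cdot(\nabla\bU)^\top\nu .
\]
We substitute $\bT=P\bT P+O(|\bT\mm|)$ and $\nu=|\mm|^{-2}\mm+P\nu$, and set
\[
G=|\mm|^{-2}P\bT P+\bn\otimes\bn .
\]
Since $\bn\cdot(\nabla\bU)^\top\mm=\frac12|\mm|\,\bn\cdot\bD(\bU)\bn$, we find
\begin{equation}\label{key}
-\bT\bq\cdot\bU_r=G\bq\cdot(\nabla\bU)^\top\mm
+O\bigl(|\bq|(|\bD(\bU)|+|P(\nabla\bU)P|)\bigr)+O(|\bT\mm||\bq||\nabla\bU|).
\end{equation}
The last term gives a remainder, by \eqref{pt} and \eqref{sizes}. The matrix $G$ is symmetric, and
$|D_sG|\le C_0$. Because $\bT=2\mu NP+O(\kappa^{1/2})$, we have $G\ge C_0^{-1}\bI$ for large $s$.
This is where the sign of the tension is used. By \eqref{e3},
\[
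\kappa G\bq\cdot(\nabla\bU)^\top\mm=\tfrac12D_s(\kappa G\bq\cdot\bq)+O(\kappa|\bq|^2)-\kappa G\bq\cdot e_3 .
\]

We now define
\[
E(s)=\int_Q\bigl(|\bU|^2+\eta^2+\kappa G\bq\cdot\bq\bigr)J\,d\omega\,dy .
\]
We insert \eqref{e1}, \eqref{e4} and \eqref{key} in \eqref{main}, and add \eqref{e2} multiplied by
$\eta J$ and integrated over $Q$. The errors $e_1,\dots,e_4$ give remainders by \eqref{sizes}.
By \eqref{K2} and Young's inequality we arrive at
\begin{equation}\label{energy}
\frac{dE}{ds}+\frac\mu2\kappa\int_Q|\bD(\bU)|^2J\le C_0E+\CR(s)+2\Bigl|\int_Q[Z^K,J]\bF\cdot\bU\Bigr|,
\end{equation}
where $\CR$ is a remainder and \emph{$C_0$ does not depend on $K$}. By \eqref{Co}, the integral
over $I$ of the last term is at most
\[
C\bigl(|ZJ|_0\|\bF\|_{K-1}+\kappa^{3/4}\|\bg\|_K\bigr)(\CN+1).
\]
For $Z=\pd_s$ we have $|ZJ|_0\le C_0\kappa^{3/4}$, so that this term is a remainder too.

\medskip\noindent\emph{Step 6. Summation.}
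Set $\gamma=1+C_0/2$ with $C_0$ from \eqref{energy}. Divide $[s_0,S]$ into windows. Let $\CM^2$,
$\CM_Z^2$ and $\CF^2$ be the sums over these windows of $e^{-2\gamma s_I}$ times $\CN^2$, $\CN_Z^2$ and
$\|\bF\|_{K-1}^2$, respectively. They are finite, since the solution is smooth.

By \eqref{sizes} there is $s'\in[s_0,s_0+1]$ with $e^{-2\gamma s'}E(s')\le Cd^2$. We multiply
\eqref{energy} by $e^{-2\gamma s}$ and integrate from $s'$ to $S$. On $[s_0,s']$ we use \eqref{sizes}
directly. By \eqref{back} we obtain, for any $\lambda>0$ and $s_0\ge s_\lambda$,
\[
\CM_{Z_0}^2\le\lambda\CM^2+C_\lambda d^2,\qquad
\CM_{Z_i}^2\le\lambda\CM^2+C_\lambda d^2+C\CF(\CM+1)\quad(1\le i\le N).
\]
By \eqref{low2} and \eqref{pure}, $\CF\le\lambda'\CM+C_{\lambda'}(\CM_{Z_0}+1)$ for any $\lambda'>0$ if $s_0$ is large.
Also $\CM\le C\sum_i\CM_{Z_i}+C$. Choosing first $\lambda'$ small, then $\lambda$ small, and then $s_K$ large, we get
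$\CM\le Cd$. Every window is covered by at most three windows of the partition, and the
theorem follows.
\end{proof}

\section{A proof of the global in time theorems}

We first show that the crude bound of Theorem \ref{thm:grow} implies estimates which
are better than \eqref{H}.

\begin{lem}\label{lem:low}
For every $l\ge3$ there is $K_l$, depending only on $l,\gamma,N$, with the following property.
Let $K\ge K_l$, and assume \eqref{H} and $|\bff|_K\le\kappa^{7/8}$ on $[s_0,S]$. Suppose that
$|\bg|_l\le\Lambda$ at $s=s_0$ and that $\CN_K(I)\le\Lambda e^{\gamma s_I}$ for all windows. Then
\begin{gather}
|\bw|_{l+1}+|\pd_s\bg|_{l-1}+|\nabla\bw+N\bn\otimes\bn|_{l-1}+|\pi+2\mu N|_{l-1}\le C\kappa^{2/3},\label{l1}\\
|\bg|_{l-1}\le C,\qquad|\bT\mm|_{l+1}\le C\kappa^{3/2},\qquad
|\pd_s\bw+\bw|_{l-2}\le C(\kappa+|\bff|_{l-2}),\label{l2}
\end{gather}
where $C$ depends on $\Lambda$ and $K$, but not on $s_0$ or $S$.
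\end{lem}

\begin{proof}
By Lemma \ref{lem:alg}\,(1) and \eqref{theta},
$\|(\bg,\bw,\nabla\bw,\bT,\bF)\|_{K-1}\le Ce^{(\gamma+1)s_I}$. The identities $\pd_yr=\ep h$,
$\pd_y\bw=\ep h\bw_r$ and \eqref{trac} give the same bound for $\|\pd_y(r,\bw,\bT\mm)\|_{K-2}$. Hence
\[
\sup_{0\le y\le1}\|(r,\bw,\bT\mm)\|_{W^{K-2}_2(I\times\Sigma)}\le Ce^{(\gamma+1)s_I}.
\]
For each $y$ we interpolate between this and the bounds $|r|_0\le r_0$,
$|\bw|_0\le\kappa^{3/4}$ and $|\bT\mm|_0\le C_0\kappa^{7/4}$. In the estimate of the $C^{l+1}$ norm, the high
norm appears with the exponent $(l+1)/(K-2-N/2)$. Put $\sigma=1/(12(l+2))$. Since $\gamma$
does not depend on $K$, we can choose $K_l$ so large that
\[
|r|_{l+1}\le C\kappa^{-\sigma},\qquad|\bw|_{l+1}\le C\kappa^{3/4-\sigma},\qquad|\bT\mm|_{l+1}\le C\kappa^{3/2}.
\]

From $\pd_sr=\bw\cdot\mm$ and the definition of $\ba$ we get
$|\pd_sr|_l+|\ba|_{l+1}\le C\kappa^{2/3}$. The right-hand side is integrable in $s$, so $|r|_l\le C$. For each
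$y$, the transport equation for $J$ in \eqref{kin} and Gronwall's lemma give
$\|J\|_{C^l(\Sigma)}\le C$. The same equation then gives $|\pd_sJ|_{l-1}\le C\kappa^{2/3}$. This proves the
bounds for $\bg$, and Lemma \ref{lem:alg}\,(2) completes the proof of \eqref{l1}.

Next we take $\varphi$ independent of $y$ in \eqref{weak}. We find
\begin{equation}\label{avg}
\int_0^1J\bF\,dy=\kappa\,\mathcal P\int_0^1J\bT B\,dy,
\end{equation}
where $\mathcal P=-\nS^*$ is a fixed first order operator on $\Sigma$. So the left-hand side is at most
$C\kappa$ in $|\cdot|_{l-2}$. On the other hand, $\pd_y\bw=\ep h\bw_r$ and $\pd_yr=\ep h$ imply
\begin{equation}\label{fluc}
|\pd_y(D_s\bw+\bw)|_{l-2}\le C\ep .
\end{equation}
Thus $D_s\bw+\bw$ differs from its $J$-weighted mean in $y$ by at most $C\ep$ in this norm, and
$|D_s\bw+\bw|_{l-2}\le C(\kappa+|\bff|_{l-2})$. Since $|\ba\cdot\nS\bw|_{l-2}\le C\kappa^{4/3}$, we obtain \eqref{l2}.
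\end{proof}

The following criterion is the basis of both Theorem \ref{thm:stab} and Theorem \ref{thm:shape}.

\begin{prop}\label{prop:glob}
Let $M\ge1$ and $k\ge k_*$, and let $\gamma$ be as in Theorem \ref{thm:grow}. There are $K$, $s_*$ and $C$
with the following property. Let $s_0\ge s_*$. Let $\bff(s,\omega,y)$ be smooth, with
$|\bff|_K\le\kappa^{7/8}$ and $\bff=0$ for $s\ge s_0+2$. Let a solution of \eqref{SS} be a shell over $\Sigma$
on $I_0=[s_0,s_0+1]$, and assume that on $I_0$
\begin{equation}\label{I}
\begin{gathered}
|r|\le r_0-M^{-1},\qquad h\ge2M^{-1},\qquad|\bg|_{k+2}\le M/2,\qquad\CN_K(I_0)\le e^{\gamma s_0},\\
|\bw|_1+|\nabla\bw+N\bn\otimes\bn|_1+|\pi+2\mu N|_1\le\kappa^{7/8}.
\end{gathered}
\end{equation}
Then the solution is global and smooth, it is a shell over $\Sigma$ on $[s_0,\infty)$, and it is expanding. Moreover,
\begin{equation}\label{close}
|\bg(s)-\bg(s_0)|_{k+1}\le Ce^{-2s_0/3}\qquad(s\ge s_0).
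\end{equation}
\end{prop}

\begin{proof}
Take $l=k+2$ and $K=K_l$. By Proposition \ref{prop:loc}\,(1) the solution extends smoothly to a
maximal interval, and we transport $y$ with the fluid. Let $S^*$ be the supremum of all $S$
such that the solution is a shell satisfying \eqref{H} on $[s_0,S]$. By \eqref{I}, $S^*\ge s_0+1$.

On such an interval Theorem \ref{thm:grow} applies with $d\le2$. So Lemma \ref{lem:low} applies with
$\Lambda$ independent of $s_0$ and $S$. Integrating \eqref{l1} gives \eqref{close}. Integrating the last
inequality of \eqref{l2} gives
\[
|\bw|_1\le e^{-(s-s_0)}e^{-7s_0/8}+C\int_{s_0}^se^{-(s-s')}e^{-7s'/8}\,ds'\le C\kappa^{7/8}.
\]
If $s_*$ is large, these two bounds and \eqref{l1} show that $|r|\le r_0-1/(2M)$ and that
all inequalities in \eqref{H} hold strictly, with a margin independent of $S$.

Suppose that $S^*$ is finite. If the solution exists beyond $S^*$, then by the implicit function theorem it
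remains a shell for a while, and \eqref{H} persists. This contradicts the definition of $S^*$.
So $e^{S^*}$ is the maximal time of existence. But $|r|_{k_*}$ and $|\bw|_{k_*}$ are bounded, and
$D_t=t^{-1}(\pd_s+\ba\cdot\nS)$. Hence Proposition \ref{prop:loc}\,(2) applies with
\[
Y_t(\omega,y)=t\bigl\{\omega+\bigl((1-y)r(s,\omega,0)+y\,r(s,\omega,1)\bigr)\nu(\omega)\bigr\},
\]
and we again have a contradiction. Thus $S^*=\infty$.

Now let $l$ be arbitrary, and take $K=K_l$ and $s_1\ge\max(s_K,s_0+2)$. Hypothesis \eqref{H} holds
on $[s_1,\infty)$ with the same $M$, and hence with the same $\gamma$. We apply Theorem \ref{thm:grow} and
Lemma \ref{lem:low} there, with constants which now depend on the solution. We get
$|\bg|_{l-1}\le C$ and $|\pd_s\bw+\bw|_{l-2}\le C\kappa$, whence $|\bw|_{l-2}\le Cs\kappa$. The other bounds in
\eqref{exp} follow from $\pd_sr=\bw\cdot\mm$, Lemma \ref{lem:alg}\,(2) and the bound for $\bT\mm$ in \eqref{l2}.
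\end{proof}

\noindent{\bf A proof of Theorem \ref{thm:stab}.}
By Definition \ref{def:exp} we can choose $M$ such that the given solution satisfies
$|r|\le r_0-2/M$, $h\ge3/M$ and $|\bg|_{k_*+2}\le M/3$ for all large $s$. Let $K$ and $s_*$ be given by
Proposition \ref{prop:glob} with $k=k_*$. By \eqref{exp}, $\CN_K(I)$ is bounded as $s_I\to\infty$, and
$se^{-s}=o(\kappa^{7/8})$. Hence we can fix $s_0\ge s_*$ such that all inequalities in \eqref{I} are strict.

By Proposition \ref{prop:loc}\,(3), solutions with nearby data exist up to $s=s_0+1$ and are
as close as we wish to the given one on $I_0$, in any prescribed $C^l$ norm. We carry the
function $y$ over to such a solution at $s=s_0$ by the comparison diffeomorphism, and then transport it
with the new flow. As $s_0$ is fixed, the new solution is a shell over $\Sigma$ on $I_0$ and satisfies
\eqref{I}. Proposition \ref{prop:glob} with $\bff=0$ completes the proof. \qed

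\medskip\noindent{\bf A proof of Theorem \ref{thm:rad}.}
We take $t_0=0$ and use the classical reduction to an ordinary differential equation. Let
$\bv=c(t)x/|x|^N$ in $R<|x|<R_+$, where $R_+^N=R^N+\beta$ and $R'=cR^{1-N}$. This field is
harmonic and solenoidal, and the boundary condition reads $\fp=-2\mu(N-1)c|x|^{-N}$. Integrating the
momentum equation from $R$ to $R_+$, we see that \eqref{NS} is equivalent to
\[
c'A+\tfrac12c\,\frac{dA}{dt}=-2\mu(N-1)c\,(R^{-N}-R_+^{-N}),\qquad A=A(R).
\]
Therefore
\[
c\sqrt{A(R)}=(c_0-c_*)\sqrt{A(R_0)}+2\mu(N-1)\beta\int_R^\infty\frac{dz}{z(z^N+\beta)\sqrt{A(z)}} .
\]
The function $R^{2N-2}A(R)$ is smooth in $1/R$ near $0$, with value $\beta/N$ at $0$. Hence
$R'=\Psi(1/R)$ with $\Psi$ smooth on $[0,1/R_0]$, and
\[
V:=\Psi(0)=\sqrt{NA(R_0)/\beta}\,(c_0-c_*).
\]
So the solution is global. If $c_0<c_*$, then $R$ is bounded. If $c_0=c_*$, then $R'\le C/R$, so
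$R\le Ct^{1/2}$ for large $t$. In neither case is the solution expanding.

Let $c_0>c_*$. Then $R/t\to V>0$, and $\zeta=R/t-V$ satisfies
$\pd_s\zeta+\zeta=\Psi(\kappa/(V+\zeta))-V=O(\kappa)$. By induction, $|\pd_s^i\zeta|\le C_is\kappa$ for all $i$. Let $\Sigma$ be the
sphere of radius $V$, and put $y=(|x|^N-R^N)/\beta$. For large $s$ the solution is a shell with
\[
r=\bigl((V+\zeta)^N+\ep\beta y\bigr)^{1/N}-V,\qquad h=\frac\beta N(V+r)^{1-N},\qquad\bw=(\pd_sr)\nu,
\]
and
\[
\nabla\bw=\Bigl(-N+\frac{\pd_sh}h\Bigr)\nu\otimes\nu+\frac{\pd_sr}{V+r}(\bI-\nu\otimes\nu).
\]
Moreover $\pi=2\mu(-N+\pd_sh/h)$ at $y=0$, and $\pd_y\pi=-\ep\kappa^{-1}h(\pd_s^2r+\pd_sr)$. These formulas give
\eqref{exp}. The last assertion of the theorem follows from Theorem \ref{thm:stab}. \qed

\medskip\noindent{\bf A proof of Theorem \ref{thm:shape}.}
We construct an explicit solution of \eqref{SS} with a small force, and then switch the force off.
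In the coordinates $(\omega,r)$ near $\Sigma$ we put
\[
\Phi(\omega,r)=\int_0^rj(\omega,r')\,dr',\qquad\bar y=\frac{\Phi}{\ep\rho_0(\omega)},\qquad\bw^0=-\frac{N\Phi}{j}\,\nu,
\]
and we let the fluid occupy $0<\bar y<1$. Then $\dv\bw^0=-N$, and $\bar y$ is transported by $\bw^0$.

Write $O_*(\delta)$ for a function all of whose derivatives in $(s,\omega,\bar y)$ are bounded by constants times $\delta$.
The gradient $\nabla$ maps $O_*(\ep^i)$ to $O_*(\ep^{i-1})$. We have $r=O_*(\ep)$ and
\[
\bar\bn:=\nabla\bar y/|\nabla\bar y|=\nu+O_*(\ep),\qquad\nabla\bw^0=-N\nu\otimes\nu+O_*(\ep).
\]
Hence $\tau:=(\bI-\bar\bn\otimes\bar\bn)\bD(\bw^0)\bar\bn=O_*(\ep)$. To cancel this shear stress we set
\[
\bw^1=\DV\Bigl\{\frac{\bar y^2(1-\bar y)^2}{2|\nabla\bar y|^2}(\bar\bn\otimes\tau-\tau\otimes\bar\bn)\Bigr\}=O_*(\ep^2).
\]
The matrix in braces is antisymmetric, so $\dv\bw^1=0$. On the boundary, $\bw^1=0$ and
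$\nabla\bw^1=-\tau\otimes\bar\bn$. Therefore $\bw=\bw^0+\bw^1$ and $\pi=\mu\bar\bn\cdot\bD(\bw)\bar\bn$ satisfy the divergence
condition and both boundary conditions exactly. Since $\bT=2\mu N(\bI-\nu\otimes\nu)+O_*(\ep)$, we have
\[
\bff^0:=D_s\bw+\bw-\kappa\DV\bT=O_*(\kappa).
\]

Define $y$ by $D_sy=0$ and $y=\bar y$ at $s=s_0$. Since $D_s\bar y=\bw^1\cdot\nabla\bar y=O_*(\ep)$, we have
$y=\bar y+O_*(\ep)$ on $[s_0,s_0+2]$, and $y=\bar y$ on the boundary. So for large $s_0$ we have a shell with
$r=O_*(\ep)$ and $h,J=\rho_0+O_*(\ep)$.

Let $\chi$ be smooth, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$, and put
$\bff=\chi(s-s_0)\bff^0(s,\omega,y)$. We may assume that $k\ge k_*$. Choose $M$ in terms of $\rho_0,r_0,k$, and then
$K$ by Proposition \ref{prop:glob}. For all large $s_0$ we have $|\bff|_K\le\kappa^{7/8}$, and the explicit solution
satisfies \eqref{I}. Its continuation with the force $\bff$ is thus global and expanding, and it solves
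\eqref{NS} for $t\ge t_0:=e^{s_0+2}$. By \eqref{close}, its profile differs from $(0,\rho_0)$ by at most
$Ce^{-2s_0/3}$ in $C^k(\Sigma)$. \qed

\medskip\noindent{\bf A proof of Theorem \ref{thm:asy}.}
By \eqref{exp} and \eqref{kin}, $\pd_sr$ and $\pd_sJ$ are at most $C_ks\kappa$ in every norm $|\cdot|_k$. So $r$ and $J$ converge
at this rate, and $r_\infty$ does not depend on $y$ because $\pd_yr=\ep h$. The area element of a surface
$y={\rm const}$ is $j|\mm|\,d\omega$. Hence $\rho=\lim\int_0^1h\,dy/|\mm|$, which gives the thickness. The formulas for $\bv$,
$\nabla_x\bv$ and $\fp$ restate \eqref{exp}.

Now $\bff=0$ and $D_t\bv=t^{-1}\bF$. The relations \eqref{avg} and \eqref{fluc} hold, and $\ep\le\kappa^2$. They give
$\kappa^{-1}\bF=\bb(\omega)+O(s\kappa)$ with a smooth field $\bb$, which we regard as defined on $\Sigma_\infty$. In
\eqref{weak} we take for $\varphi$ a smooth function of $X$, divide by $\kappa$ and let $s\to\infty$. This yields
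\[
\int_{\Sigma_\infty}\rho\,\bb\cdot\varphi=-2\mu N\int_{\Sigma_\infty}\rho\dv_{\Sigma_\infty}\varphi,
\qquad\text{that is,}\qquad\bb=2\mu N(\nabla_{\Sigma_\infty}\log\rho+\mathbf H).
\]
Along a particle path $dX/ds=\bw=O(s\kappa)$. Hence $X=V+O(s\kappa)$ for some $V\in\Sigma_\infty$, and $x'(t)\to V$.
Thus $x''(t)=t^{-2}\bb(V)+O(t^{-3}\log t)$, and two integrations finish the proof. \qed

\appendix
\section{A proof of the inequalities \eqref{K1} and \eqref{K2}}

The measure $dX$ is comparable to $\ep\,d\omega\,dy$, so we may use the norms of $L_2(t^{-1}\Omega_t)$.

For \eqref{K1} we decompose the shell into cells, as is usual for thin domains \cite{KV}.
Fix $L\ge1$. Consider the part of the shell over a geodesic ball of $\Sigma$ of radius $L\ep$, and dilate
it by $\ep^{-1}$. By \eqref{H}, the function $r(s,\cdot,0)$ is bounded in $C^2$, and $\int_0^1h\,dy$ is
bounded in $C^1$ and bounded from below. So the dilated cell $\mathcal C$ is the image of the slab
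$\{|\xi'|<L,\ 0<\xi_N<1\}$ under a map which is $C_L\ep$-close in $C^1$ to an affine map.
The linear part of this affine map and its inverse are bounded by $C_0$.

Korn's inequality \cite{DL} holds uniformly on these affine images, and it is stable under $C^1$-small
deformations. Hence, for small $\ep$, there are an antisymmetric matrix $A$ and a vector $b$ with
\[
\|\varphi-A\xi-b\|_{W^1_2(\mathcal C)}\le C_L\|\bD(\varphi)\|_{L_2(\mathcal C)} .
\]
The norm of an antisymmetric matrix is bounded by $\sqrt2$ times the norm of its restriction to
any hyperplane, in the Hilbert-Schmidt sense. The cell has width comparable to $L$ in $N-1$ directions. Therefore
\[
L\|A\|_{L_2(\mathcal C)}\le C_0\|A\xi+b\|_{L_2(\mathcal C)}
\]
for small $\ep$, with $C_0$ independent of $L$. The two inequalities give
\[
\|\nabla\varphi\|_{L_2(\mathcal C)}\le C_L\|\bD(\varphi)\|_{L_2(\mathcal C)}+C_0L^{-1}\|\varphi\|_{L_2(\mathcal C)} .
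\]
We undo the dilation and sum over a covering of $\Sigma$ whose overlap is bounded independently of
$L$. Taking $L$ large proves \eqref{K1}.

For \eqref{K2} we work on a closed surface $y={\rm const}$. By \eqref{H}, its second fundamental form is
bounded by $C_0$. Let $\psi=P\varphi$ and let $\nabla'$ be the covariant derivative of the surface. Then
$P(\nabla\varphi)P=\nabla'\psi+O(|\varphi|)$. Integration by parts gives
\[
\frac12\int|\nabla'\psi+(\nabla'\psi)^\top|^2
=\int\bigl\{|\nabla'\psi|^2+(\dv'\psi)^2-{\rm Ric}(\psi,\psi)\bigr\}.
\]
The left-hand side is at most $C_0\int(|\bD(\varphi)|^2+|\varphi|^2)$, and the Ricci curvature is bounded by $C_0$.
Integrating in $y$, we obtain \eqref{K2}.

\end{document}
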